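# Exact and efficient regression inference under arbitrary stationary errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct tests of linear restrictions in a fixed-design regression that have level α at every sample size and under every strictly stationary error process. No normality, moment, mixing or ergodicity condition is imposed. For the usual time series designs this guarantee is asymptotically free: under short-memory errors the test agrees, with probability tending to one, with the generalized least squares test that knows the covariance matrix. We then determine what is possible for an arbitrary design. One geometric quantity gives the finite-sample minimax detection threshold over all valid tests, up to constants. Under a mild condition at the ends of the sample, efficient valid tests exist if and only if this quantity tends to zero.

## 1. Introduction

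Consider the model
$$Y=X\beta+U,\qquad H_0:R\beta=0,$$
where $X$ is a fixed $n\times k$ matrix of rank $k<n$ and $R$ is $q\times k$ of rank $q\ge1$. Hypotheses $R\beta=r$ reduce to this case by translation, and confidence sets follow by inversion. Random regressors independent of $U$ are covered by conditioning.

Call a test **valid at level α** if it rejects with probability at most α whenever $H_0$ holds and $U=(U_1,\dots,U_n)$ is a segment of a strictly stationary process. We ask whether useful valid tests exist, and how much power validity costs.

### Previous results

Preinerstorfer and Pötscher (2016) showed that standard autocorrelation robust (HAC) tests generically break down in size or power, already for Gaussian AR(1) errors. Preinerstorfer (2017) proved the same for the prewhitened tests of Andrews and Monahan (1992) and Newey and West (1994). Both papers repair the tests with artificial regressors, provided the nearly singular covariance matrices resemble AR(1) matrices. The second paper leaves open whether this restriction can be removed.

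The strongest finite-sample results in this line are due to Pötscher and Preinerstorfer (2018, 2019). For generic designs, a sufficiently large critical value controls the size of a HAC test over all stationary *Gaussian* processes (and certain related families). Their conditions are often also necessary for the statistics considered. They do not determine the cost in local power. Proposition 8 below shows that all local power can be lost.

Optimality theories for HAC-type tests restrict the spectral density (Lazarus, Lewis and Stock 2021; Dou 2024). For inference on a mean, some restriction is unavoidable (cf. Pötscher 2002). The permutation tests of Romano and Tirlea (2024) are asymptotically valid under mixing.

Distribution-free finite-sample tests with nuisance regressors are known for *exchangeable* errors (Lei and Bickel 2021; Guan 2024; Wen, Wang and Wang 2025). Guan's test has level $2\alpha$, and the factor two is sharp for its group version (Li, Zhou and Zhang 2026). Under stationarity alone there are time-shift tests of the independence of two series (Harris 2020; Yuan and Shou 2024; Liang, Dyson, Barber and Holz 2025). These have no nuisance regressors and lose a constant factor in the level.

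### What is new

1. Any Wald-type statistic, including a prewhitened HAC statistic, yields an explicit p-value that is valid under all stationary errors (Theorem 1).
2. For standard designs, one such test is asymptotically equivalent to the oracle GLS test (Theorem 2).
3. For every design with $n\ge4k$, we find the minimax detection threshold over *all* valid tests, up to constant factors in the threshold and the level (Theorem 3).
4. We give a necessary and sufficient condition for validity to cost no power asymptotically (Theorem 4). When the nuisance regressors are trends and seasonals, it is an explicit condition on the periodogram of the tested regressors, and the same condition is decisive in the Gaussian model (Corollary 5).

The construction in Theorem 1 combines Harris's time shifts with Guan's pairwise augmented regressions. Its proof is related to the tournament argument of Barber, Candès, Ramdas and Tibshirani (2021). Adaptive GLS goes back to Hannan (1963).

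## 2. Results

Let $\mathcal M=\operatorname{span}(X)$ and $\mathcal Z=\{X\beta:R\beta=0\}$, and write $\mu=X\beta$. Let $M$ be the orthogonal projection onto $\mathcal M^\perp$. Let the columns of the $n\times q$ matrix $A$ be an orthonormal basis of $\mathcal M\cap\mathcal Z^\perp$, so that $\|A'\mu\|=\operatorname{dist}(\mu,\mathcal Z)$. Let $c_\alpha$ be the upper α-quantile of $\chi_q=\sqrt{\chi_q^2}$.

For a vector or matrix $y$ with $n$ rows, $y_{[s]}$ is obtained by deleting the first $s$ rows if $s\ge0$, and the last $|s|$ rows if $s<0$. The same notation applies to subspaces. For an integer $1\le L\le n$, the Bartlett weights are
$$w_s=(L-|s|)/L^2,\qquad |s|<L.$$
They sum to one and are at most $1/L$.

### 2.1 An exact p-value

Let $S(y;X_1,X_2)$ be a measurable statistic for testing $Rb_1=0$ in the regression of $y$ on $(X_1,X_2)$. We require only that
$$S(y+X_1b_1+X_2b_2;X_1,X_2)=S(y;X_1,X_2)\quad\text{whenever }Rb_1=0. \tag{1}$$
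The usual Wald statistics satisfy (1), with or without prewhitening and data-driven bandwidths, if they are set to zero when they are undefined or $Rb_1$ is not identified.

Regress the data on the design together with a shifted copy of it, and test each copy in turn:
$$S_s(y)=S(y_{[s]};X_{[s]},X_{[-s]}),\qquad \tilde S_s(y)=S(y_{[s]};X_{[-s]},X_{[s]}).$$
Let $\succ$ be any measurable relation on $\mathbb R$ such that $a\succ b$ and $b\succ a$ never hold together. Put
$$p_s=1-\mathbf 1\{S_s\succ\tilde S_s\}+\mathbf 1\{\tilde S_s\succ S_s\},\qquad p=\sum_{|s|<L}w_s\,p_s .$$

**Theorem 1.** *For all $n,X,R,L,S,\succ$ and α, the test that rejects when $p(Y)\le\alpha$ is valid at level α.*

The ordinary order $>$ would make $p$ about twice a rank p-value. We avoid this loss by choosing
$$a\succ b\iff a>c\ge b\ \text{ or }\ a>b+d, \tag{2}$$
where $c$ is a conventional critical value and $d\in[c,\infty]$ is large.

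### 2.2 Oracle efficiency

In asymptotic statements $k$ and $q$ are fixed and $X$ depends on $n$. For a subspace $\mathcal W\subset\mathbb R^n$ with orthonormal basis $W$, define its *spectral leverage*
$$\ell(\mathcal W)=\frac1n\sup_\omega\Big\|\sum_{t=1}^nW_{t\cdot}e^{i\omega t}\Big\|^2 .$$
Write $\ell_A=\ell(\operatorname{span}A)$. Call a subspace $\mathcal D$ *shift-invariant* if $\mathcal D_{[s]}=\mathcal D_{[-s]}$ for all $s$. Polynomial trends and full sets of seasonal dummies span such subspaces. We use two conditions on the design.

**(L)** The diagonal entries $h_{tt}$ of $I-M$ satisfy $\sum_{t\in J_n}h_{tt}\to0$ for all intervals $J_n$ of length $o(n)$.

**(S)** $\mathcal M=\mathcal D\oplus\mathcal W$, where $\mathcal D\subset\mathcal Z$ is shift-invariant and $\ell(\mathcal W)\to0$. The sum need not be orthogonal.

Both hold almost surely for stationary ergodic regressors without spectral atoms, accompanied by trends and seasonals (Example 1).

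For $N\ge3$, let $\mathcal P_N$ consist of the processes $U_t=\sum_{j\in\mathbb Z}\psi_j\varepsilon_{t-j}$ with i.i.d. innovations of mean zero and variance one such that
$$E\varepsilon_t^4\le N,\qquad\sum_j(1+|j|)^{1/N}|\psi_j|\le N,\qquad f(\omega):=\Big|\sum_j\psi_je^{ij\omega}\Big|^2\ge1/N .$$
These classes are used only to evaluate power.

Our statistic is a feasible GLS statistic. For $y\in\mathbb R^m$ put $\mathcal E=\operatorname{span}(X_1,X_2)$ and $\mathcal F=\{X_1b_1+X_2b_2:Rb_1=0\}$. Let $r$ be the OLS residual of $y$ from $\mathcal E$, and set $S=0$ if $r=0$. Otherwise let $H=\lceil\log(m+1)\rceil$ and
$$\hat f(\omega)=\sum_{|h|<H}(1-|h|/H)\hat\gamma(h)e^{ih\omega},\qquad\hat\gamma(h)=\frac1m\sum_tr_tr_{t+|h|}.$$
This is a Fejér mean of the periodogram, so it is strictly positive. Let $\hat g$ be the Fejér mean of order $H$ of $1/\hat f$, and let $\hat K$ be the $m\times m$ Toeplitz matrix with symbol $\hat g$. Define $S\ge0$ by
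$$S^2=\min_{v\in\mathcal F}(y-v)'\hat K(y-v)-\min_{v\in\mathcal E}(y-v)'\hat K(y-v). \tag{3}$$
This statistic satisfies (1) and is scale invariant.

The *oracle* statistic $S^*$ is (3) computed from the full sample, with $(\mathcal M,\mathcal Z,\operatorname{Cov}(U)^{-1})$ in place of $(\mathcal E,\mathcal F,\hat K)$. For Gaussian errors with known covariance, the test $\{S^*>c_\alpha\}$ is uniformly most powerful invariant.

**Theorem 2.** *Assume (L) and (S). Choose $L$ with $L/n\to0$ and $n\ell(\mathcal W)/L\to0$. Fix $0<\alpha'<\alpha<1$. Let $\varphi_n=\mathbf 1\{p\le\alpha\}$ be built from (3) and (2), with $c=c_{\alpha'}$ and $d=d_n\to\infty$. Then $\varphi_n$ is valid at level α for every $n$, and for every $N$,*
$$\sup_{\mu\in\mathcal M}\ \sup_{P\in\mathcal P_N}P\big(\varphi_n\ne\mathbf 1\{S^*>c_{\alpha'}\}\big)\to0. \tag{4}$$
*Moreover, there is a sequence $\alpha_n'\uparrow\alpha$, not depending on $N$, for which the resulting valid tests satisfy (4) with the level-α oracle test $\mathbf 1\{S^*>c_\alpha\}$.*

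### 2.3 Arbitrary designs

For $0<\eta\le1$ define the *spurious regression modulus*
$$\kappa_\eta=\sup\Big\{b\ge0:\ P\big(\|MV\|\le1,\ \|A'V\|\ge b\big)\ge\eta\ \text{ for some stationary }V\Big\}.$$
It is the largest effect that a stationary sequence can imitate, a fraction η of the time, with residual *sum* of squares at most one. Proposition 7 gives computable upper and lower bounds.

**Theorem 3.** *Let $0<\alpha\le1/2$.*

*(a) Let φ be valid at level α. Let $\eta>\alpha$, $0<b<\kappa_\eta$ and $\sigma,t>0$. Then there is $\mu\in\mathcal M$ with $\|A'\mu\|\ge tb\sigma$ such that the power of φ at $N(\mu,\sigma^2I)$ is at most $\Phi(\Phi^{-1}(\alpha/\eta)+t)$.*

*(b) For $0<\delta<1$ and $\Lambda\ge1$ there is $C=C(\alpha,\delta,\Lambda,k)$ with the following property. For every design with $n\ge4k$, some valid level-α test has power at least $1-\delta$ at $N(\mu,\Sigma)$ whenever, for some $\sigma>0$,*
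$$\sigma^2I\le\Sigma\le\Lambda\sigma^2I,\qquad\mu\in\mathcal M,\qquad\|A'\mu\|\ge C\sigma(1+\kappa_{\alpha/4}).$$

Let $\Delta_\alpha$ be the infimum of those λ for which some valid level-α test has power at least $0.9$ at every $N(\mu,\sigma^2I)$ with $\mu\in\mathcal M$ and $\|A'\mu\|\ge\lambda\sigma$. Since $\Phi(1)<0.9$, Theorem 3 and the Neyman–Pearson lemma give
$$\boxed{\ \max(1,\kappa_{2\alpha})\ \le\ \Delta_\alpha\ \le\ C(\alpha,k)\,(1+\kappa_{\alpha/4}).\ }$$
The constant does not depend on $n$, $X$ or $R$, and infinite values are allowed.

Now let $\Pi_\alpha(\lambda)$ be the power of $\{\|A'Y\|>c_\alpha\sigma\}$ at $N(\mu,\sigma^2I)$ when $\|A'\mu\|=\lambda\sigma$. This is the maximin power when the errors are known to be i.i.d. normal with known variance. Call a sequence of tests *efficient at level α* if, for every $\lambda>0$,
$$\liminf_n\ \inf\big\{E_{N(\mu,\sigma^2I)}\varphi_n:\ \sigma>0,\ \mu\in\mathcal M,\ \|A'\mu\|\ge\lambda\sigma\big\}\ge\Pi_\alpha(\lambda).$$
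The next result needs only the following consequence of (L).

**(E)** For every $m_n=o(n)$, the sum of squares of the first $m_n$ and last $m_n$ rows of $A$ tends to zero.

**Theorem 4.** *Assume (E). Valid efficient sequences of tests exist at every level $\alpha\in(0,1)$ if and only if $\kappa_\eta\to0$ for every $\eta\in(0,1]$. Even without (E), their existence at one level α forces $\kappa_\eta\to0$ for all $\eta>\alpha$.*

**Corollary 5.** *Assume (L), and let $\mathcal Z$ be shift-invariant. The following are equivalent.*

1. *$\ell_A\to0$.*
2. *Valid efficient sequences exist at every level.*
3. *At every level there is an efficient sequence that controls size over all Gaussian errors with positive definite Toeplitz covariance.*

The efficiency statements are first order. The sequence $\alpha'_n$ and the efficient tests in Theorem 4 come from diagonal arguments, whereas the test in (4) is fully explicit.

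## 3. Proof of Theorem 1

For a sequence $u$, let $u^{(j)}=(u_{j+1},\dots,u_{j+n})$ be its $j$th *window*. Two windows agree on their overlap:
$$(u^{(j)})_{[s]}=(u^{(j+s)})_{[-s]}. \tag{5}$$
Let $U$ be stationary, let $I_j$ indicate that $U^{(j)}$ lies in a given Borel set, and put $\pi=EI_0$. As in Khintchine's recurrence theorem,
$$\sum_sw_sE[I_0I_s]=E\Big(\frac1L\sum_{j=0}^{L-1}I_j\Big)^2\ge\pi^2. \tag{6}$$

Under $H_0$, (1) gives $p(Y)=p(U^{(0)})$. By (5), $S_{-s}(U^{(s)})=\tilde S_s(U^{(0)})$ and $\tilde S_{-s}(U^{(s)})=S_s(U^{(0)})$. Hence
$$p_s(U^{(0)})+p_{-s}(U^{(s)})=2.$$
Take $I_j=\mathbf 1\{p(U^{(j)})\le\alpha\}$. Stationarity gives $E[I_0I_{-s}\,p_{-s}(U^{(0)})]=E[I_0I_s\,p_{-s}(U^{(s)})]$. Using $p_s\ge0$ and then averaging the terms $s$ and $-s$, we obtain
$$\alpha\pi\ge E[I_0\,p(U^{(0)})]\ge\sum_sw_sE[I_0I_s\,p_s(U^{(0)})]=\sum_sw_sE[I_0I_s]\ge\pi^2 .$$
Thus $\pi\le\alpha$. ∎

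## 4. Proof of Theorem 2

Embed finite vectors in $\ell^2(\mathbb Z)$ by padding with zeros, and let $(\tau^sv)_t=v_{t-s}$. Then $y_{[s]}$ and $X_{[-s]}$ are the restrictions of $y$ and $\tau^sX$ to
$$O_s=\{1,\dots,n\}\cap\{s+1,\dots,s+n\}.$$
If $W$ is an orthonormal basis of a subspace $\mathcal W$, Parseval's identity gives
$$\sum_{s\in\mathbb Z}\|(\tau^sW)'b\|^2\le n\,\ell(\mathcal W)\,\|b\|^2,\qquad b\in\ell^2(\mathbb Z). \tag{7}$$

Validity follows from Theorem 1. To prove (4), we let $\mu\in\mathcal M$, $P\in\mathcal P_N$ and the shifts depend arbitrarily on $n$. Convergence along all such sequences is uniform convergence.

Let $K$ be the convolution operator with symbol $1/f$. Its spectrum lies in $[N^{-2},N]$. Put $\xi(v)=\sum_t(Kv)_tU_t$, applied columnwise to matrices. Then $\operatorname{Cov}(\xi(u),\xi(v))=u'Kv$. The functions $f$ and $1/f$ are equicontinuous over $\mathcal P_N$, so their Fejér means converge uniformly over the class.

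**Step 1: the estimated weights.** Consider the regression on $O=O_s$, $|s|<L$. Its residual differs from $U|_O$ by a projection of rank at most $2k$, which has norm $O_P(1)$. Replacing the residual by $U|_O$ therefore changes all the $\hat\gamma(h)$ by $O_P(n^{-1/2})$, uniformly in $h$. The sample autocovariances of $U$ have bias $O(H/n)$ and, by Bartlett's formula, variance $O(1/n)$, uniformly in $|h|<H$.

Let $f_H$ be the Fejér mean of $f$, and $g_H$ that of $1/f_H$. It follows that $\sup|\hat f-f_H|=O_P(Hn^{-1/2})$. Since $f_H\ge1/N$,
$$\sup|\hat g-g_H|=O_P(Hn^{-1/2}),\qquad\sup|g_H-1/f|\to0 .$$
Let $K_H$ be the Toeplitz matrix on $O$ with symbol $g_H$. The matrix $\hat K-K_H$ has fewer than $2H$ nonzero diagonals, with values bounded by $\sup|\hat g-g_H|$. For deterministic $v$ of bounded norm, summing over these diagonals gives
$$v'(\hat K-K_H)U=O_P(H^2n^{-1/2})=o_P(1).$$

**Step 2: boundary effects.** Call a deterministic sequence of vectors $v$ *flat* if $\|v\|=O(1)$ and $\max_t|v_t|\to0$. Let $v$ be flat and supported on an interval $O$. Approximating $K$ in norm by banded convolution operators shows that $Kv$ is flat and that its norm outside $O$ tends to zero. Hence $K_Hv=Kv+o(1)$ in $\ell^2$.

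Similarly, with $\Sigma_O=\operatorname{Cov}(U|_O)$, we have $\Sigma_O(Kv)|_O=v+o(1)$, so $\Sigma_O^{-1}v=Kv+o(1)$. For flat $u,v$ supported on $O$, and for $\tilde K$ equal to $\hat K$ or $\Sigma_O^{-1}$, we conclude that
$$u'\tilde Kv=u'Kv+o_P(1),\qquad v'\tilde KU=\xi(v)+o_P(1). \tag{8}$$
Also, $\xi(v)$ is a linear form in the innovations with flat coefficients. By Lyapunov's theorem, finitely many such forms are jointly asymptotically normal whenever their covariances converge.

**Step 3: typical shifts.** Let $Q$ and $W$ be orthonormal bases of $\mathcal M$ and $\mathcal W$. By (L) their columns are flat, and restricting $Q$ and $\tau^sW$ to $O_s$ changes them by $o(1)$.

Put $\delta_n=n\ell(\mathcal W)/L\to0$. Call $s$ *typical* if
$$\|(\tau^sW)'Q\|_F^2+\|(\tau^sW)'KQ\|_F^2\le\sqrt{\delta_n}.$$
By (7), the other shifts have total weight $O(\sqrt{\delta_n})$.

Let $s$ be typical and let $B=(Q,\tau^sW)|_{O_s}$. Since $\mathcal D_{[-s]}=\mathcal D_{[s]}$, the columns of $B$ span $\mathcal E$. They form a basis for large $n$ because $B'B\to I$. By (8),
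$$B'\hat KB=\operatorname{diag}(Q'KQ,\,W'KW)+o_P(1),\qquad B'\hat KU=\big(\xi(Q),\,\xi(\tau^sW)\big)+o_P(1).$$
Write $\mu=Qa_0$. The fitted coefficients are then
$$\hat a=a_0+(Q'KQ)^{-1}\xi(Q)+o_P(1),\qquad\hat b=(W'KW)^{-1}\xi(\tau^sW)+o_P(1),$$
with remainders that do not depend on μ.

We have $\mathcal Z=\mathcal D\oplus(\mathcal Z\cap\mathcal W)$. So in the coordinates $(a,b)$, the space $\mathcal F$ is $\{Qa\in\mathcal Z\}$ for $S_s$ and $\{Wb\in\mathcal Z\}$ for $\tilde S_s$. Each statistic is the distance from $(\hat a,\hat b)$ to its space in the metric $B'\hat KB$.

With respect to the inner product $u'Kv$, let $C_0$ be an orthonormal basis of the orthogonal complement of $\mathcal Z$ in $\mathcal M$, and $C_1$ one of the orthogonal complement of $\mathcal Z\cap\mathcal W$ in $\mathcal W$. Each has $q$ flat columns. With $S^0=\|C_0'K\mu+\xi(C_0)\|$ we obtain
$$S_s=(1+o_P(1))S^0+o_P(1),\qquad\tilde S_s=\|\xi(\tau^sC_1)\|+o_P(1). \tag{9}$$
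By (8), the first expansion also holds for $S^*$.

**Step 4: the p-value.** We have $\xi(C_0)\Rightarrow N(0,I_q)$. Along subsequences, $C_0'K\mu$ either converges or diverges in norm. In both cases $S^0$ falls in a shrinking neighbourhood of a fixed point with probability tending to zero. So (9) shows that the shifts with $\mathbf 1\{S_s>c\}\ne\mathbf 1\{S^*>c\}$ have total weight $o_P(1)$.

Next apply (7) to the columns of $K\tau^{s'}C_1$. Outside a set of pairs $(s,s')$ of vanishing $w\otimes w$-weight, both shifts are typical and $(\tau^sC_1)'K\tau^{s'}C_1\to0$ uniformly. For such pairs, $(\tilde S_s,\tilde S_{s'})$ converges to two independent $\chi_q$ variables. Computing first and second moments gives
$$\sum_sw_s\mathbf 1\{\tilde S_s>c\}\to\alpha',\qquad\sum_sw_s\mathbf 1\{\tilde S_s>d_n\}\to0$$
in probability.

By (2), $S_s>c$ implies $p_s\le\mathbf 1\{\tilde S_s>c\}+\mathbf 1\{\tilde S_s>d_n\}$, while $S_s\le c$ implies $p_s\ge1$. Therefore $p\le\alpha'+o_P(1)$ on $\{S^*>c\}$, and $p\ge1-o_P(1)$ on its complement. This proves (4).

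For the last assertion, choose $n_j\uparrow\infty$ such that, for $n\ge n_j$, the supremum in (4) with $N=j$ and $\alpha'=\alpha(1-1/j)$ is at most $1/j$. Use this value of $\alpha'$ for $n_j\le n<n_{j+1}$. The classes $\mathcal P_N$ increase with $N$, and $P(c_\alpha<S^*\le c_{\alpha_n'})\to0$ uniformly on each, by the first paragraph of this step. ∎

## 5. Proof of Theorem 3

From now on ε denotes an i.i.d. $N(0,1)$ sequence.

### The lower bound

Take a stationary $V$, independent of ε, with $P(\|MV\|\le1,\ \|A'V\|\ge b)\ge\eta$. The process $\sigma(tV+\varepsilon)$ is stationary, so φ rejects it with probability at most α. For some value of $V$ in the given event, the conditional rejection probability is thus at most $\alpha/\eta$. Hence there are $\mu\in\mathcal M$ and $e\perp\mathcal M$ with
$$\|A'\mu\|\ge tb\sigma,\qquad\|e\|\le t\sigma,\qquad E\varphi(\mu+e+\sigma\varepsilon)\le\alpha/\eta. \tag{10}$$
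The Neyman–Pearson lemma for $N(\mu+e,\sigma^2I)$ against $N(\mu,\sigma^2I)$ proves (a).

### A gluing lemma

The modulus concerns sequences with residual norm at most one, whereas data have residual norm of order $\sqrt n$. To bridge this gap we introduce a specification check. When many windows pass it, their fitted values can be glued into a single nearly noiseless sequence.

Let $n\ge4k$ and $L\le\lceil n/2\rceil$. For $|s|<L$, let $P_s=P_{-s}$ be the orthogonal projection onto $\operatorname{span}(X_{[s]},X_{[-s]})$. Put
$$\hat\sigma_s^2(y)=\frac{\|(I-P_s)y_{[s]}\|^2}{n-|s|-\operatorname{rank}P_s},\qquad\hat\sigma=\hat\sigma_0 .$$
The denominator is at least one.

Fix $\rho>0$ and $\Gamma,\Theta\ge1$. A shift $s$ is *good for $y$* if
$$\|P_s(My)_{[s]}\|\le\Gamma\hat\sigma(y)\qquad\text{and}\qquad\Theta^{-1}\hat\sigma(y)\le\hat\sigma_s(y)\le\Theta\hat\sigma(y).$$
The shift $0$ is always good. Call $y$ *regular* if $\hat\sigma(y)>0$ and at most $\rho L$ shifts with $|s|<L$ are not good. Regularity is scale invariant and depends only on $My$.

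**Lemma 6.** *Suppose $\kappa_\eta<\infty$ and put $C_*=4\Gamma\Theta^6$. For $u\in\mathbb R^{n+L-1}$, write $\sigma_j=\hat\sigma(u^{(j)})$ and let $J$ be the set of $j\in\{0,\dots,L-1\}$ for which $u^{(j)}$ is regular. There are $x\in\mathbb R^{n+L-1}$ and $J'\subset J$ with*
$$|J\setminus J'|\le6\sqrt\rho\,L+\eta(n+L)$$
*such that, for all $i,j\in J'$ and with $e_j=(I-M)u^{(j)}-x^{(j)}$,*
$$\|e_j\|\le C_*\sigma_j,\qquad\|A'x^{(j)}\|\le C_*\kappa_\eta\sigma_j,\qquad\sigma_i\le\Theta^4\sigma_j .$$

*Proof.* Put $v_j=(I-M)u^{(j)}$. Call $i,j\in J$ *compatible* if $s=j-i$ is good for $u^{(i)}$ and $-s$ is good for $u^{(j)}$.

Suppose they are, and let $o$ be the common overlap in (5). Then $\hat\sigma_s(u^{(i)})=\hat\sigma_{-s}(u^{(j)})$. Also $P_so-(v_i)_{[s]}=P_s(Mu^{(i)})_{[s]}$, and likewise for $j$. Therefore
$$\Theta^{-2}\le\sigma_i/\sigma_j\le\Theta^2,\qquad\|(v_i)_{[s]}-(v_j)_{[-s]}\|\le\Gamma(\sigma_i+\sigma_j)\le2\Gamma\Theta^2\sigma_j. \tag{11}$$

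At most $2\rho L^2$ ordered pairs in $J$ are incompatible. Let $h=\lceil\sqrt\rho L\rceil$. If $|J|\le2h-2$, take $J'=\emptyset$. Otherwise, among the $h$ smallest elements of $J$ there is one, $a$, that is incompatible with at most $2\sqrt\rho L$ elements. Among the $h$ largest there is another such element $b$, and $a\le b$. Let $J''$ consist of the $j\in J\cap[a,b]$ compatible with both. Then $|J\setminus J''|\le6\sqrt\rho L$.

Define $x$ to agree with $v_a$ on window $a$, with $v_b$ on the remaining part of window $b$, and to be zero elsewhere. These two windows cover window $j$ for every $j\in J''$. By (11),
$$\|e_j\|\le4\Gamma\Theta^2\sigma_j,\qquad\|Mx^{(j)}\|=\|Me_j\|\le r:=4\Gamma\Theta^4\sigma_a\qquad(j\in J'').$$

Repeat $x/r$ periodically and shift it by a uniformly random amount. This is a stationary process of period $n+L-1$. By the definition of $\kappa_\eta$, fewer than $\eta(n+L-1)$ indices $j\in J''$ can satisfy $\|A'x^{(j)}\|>r\kappa_\eta$. Remove them to obtain $J'$. By (11), $r\le C_*\sigma_j$ and $\sigma_i\le\Theta^2\sigma_a\le\Theta^4\sigma_j$ for $i,j\in J'$. ∎

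### The upper bound

Take $L=\lceil n/2\rceil$, $\eta=\alpha/4$ and $6\sqrt\rho=\alpha/4$. We may assume $\kappa_\eta<\infty$. Consider the test that rejects when
$$y\text{ is regular}\quad\text{and}\quad\|A'y\|>C_*(1+\kappa_\eta)\hat\sigma(y).$$
This is the classical $F$-test with an enlarged critical value and a specification check. It is invariant under scaling and under adding elements of $\mathcal Z$.

In Lemma 6, $A'u^{(j)}=A'e_j+A'x^{(j)}$, so no window in $J'$ is rejected. Since $n+L\le3L$, at most $(6\sqrt\rho+3\eta)L=\alpha L$ of the $L$ windows of *any* sequence are rejected. Taking expectations under a stationary law proves validity, for any Γ and Θ.

For the power we may take $\sigma=1$. The variables $\|P_s(MU)_{[s]}\|^2$ and $\|A'U\|^2$ have means at most $2k\Lambda$. Each $\hat\sigma_s^2$ lies between a $\chi^2_\nu/\nu$ variable and Λ times that variable, for some $\nu\ge1$. The laws of $\log(\chi_\nu^2/\nu)$, $\nu\ge1$, are tight.

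We can therefore choose Γ and Θ, depending only on $(\alpha,\delta,\Lambda,k)$, so that each shift fails to be good with probability at most $\rho\delta/4$. By Markov's inequality, $Y$ is regular with probability at least $1-\delta/2$. For a constant $C'$ with the same dependence, $\max(\hat\sigma,\|A'U\|)\le C'$ with probability at least $1-\delta/2$. On both events the test rejects if $\|A'\mu\|>C'+C'C_*(1+\kappa_\eta)$. This proves (b). ∎

The test remains valid if $\kappa_\eta$ is replaced by any upper bound, such as the one below.

## 6. Bounds on the modulus

Let $G_s$ be the $n\times q$ matrix, supported on $O_s$, for which $G_s'y$ is the OLS estimator of $A'Xb_1$ in the regression of $y_{[s]}$ on $(X_{[s]},X_{[-s]})$. Thus $G_s'v=A'v$ and $G_s'\tau^sv=0$ for $v\in\mathcal M$. The columns of $G_s-A$ are orthogonal to $\mathcal M$. So, in operator norm,
$$D_s:=\|G_s\|^2-1=\|G_s-A\|^2 .$$
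This is the relative increase in variance caused by adding the shifted design. Put $D_s=\infty$ if $A'Xb_1$ is not identified. For $q=1$,
$$1+D_s=\operatorname{dist}\big(A_{[s]},\ \mathcal Z_{[s]}+\mathcal M_{[-s]}\big)^{-2}. \tag{12}$$

**Proposition 7.** *We have $\kappa_{1/2}^2\ge\ell_A/2$. If $0<b<\kappa_\eta$, then for every $L\le n$,*
$$\eta\le\sum_sw_s\mathbf 1\{D_s>b^2/16\}+\frac{4n\ell_A}{Lb^2}. \tag{13}$$

*Proof.* Let ω attain the supremum defining $\ell_A$, and let $V_t=n^{-1/2}\cos(\omega t+\phi)$ with ϕ uniform on $[0,2\pi]$. This process is stationary and $\|V\|\le1$. Moreover $\|A'V\|^2=\ell_A/2+c\cos(2\phi+\phi_0)$ for some constants $c$ and $\phi_0$. This is at least $\ell_A/2$ with probability at least $1/2$.

For (13), take a stationary $V$ for which $I_j=\mathbf 1\{\|MV^{(j)}\|\le1,\ \|A'V^{(j)}\|\ge b\}$ has mean $\pi\ge\eta$. Put $r_j=MV^{(j)}$. On $O_s$ we have $V^{(0)}=\tau^sV^{(s)}$. Applying $G_s'$ and using $A'r_0=0$ gives
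$$A'V^{(0)}=(G_s-A)'(\tau^sr_s-r_0)+A'\tau^sr_s .$$
If $I_0I_s=1$ and $D_s\le b^2/16$, it follows that $\|A'\tau^sr_s\|\ge b/2$. By stationarity,
$$E[I_0I_s]\le\pi\mathbf 1\{D_s>b^2/16\}+4b^{-2}E\big[I_0\|A'\tau^sr_0\|^2\big].$$
Sum against $w_s$, apply (6) on the left and (7) on the right, and divide by π. ∎

## 7. Proofs of Theorem 4 and Corollary 5

### Necessity

Let $\varphi_n$ be valid and efficient at level α. Suppose that $\kappa_\eta>b>0$ along a subsequence, for some $\eta>\alpha$. Choose $t$ with $\Pi_\alpha(tb)>\alpha/\eta$, and take $\mu_n,e_n$ from (10) with $\sigma=1$. Passing to a further subsequence, we may assume that $\lambda_n=\|A'\mu_n\|\ge tb$ either diverges or is bounded.

If $\lambda_n\to\infty$, efficiency gives $E\varphi_n(\mu_n+\varepsilon)\to1$. Since $\|e_n\|\le t$, contiguity gives $E\varphi_n(\mu_n+e_n+\varepsilon)\to1$. This contradicts (10).

Suppose $\lambda_n$ is bounded. Let $z_n$ be the projection of $\mu_n$ on $\mathcal Z$, and let $E_n$ denote expectation under $N(z_n,I)$. The uniform mixture of $N(z_n+Ah,I)$ over $\|h\|=1$ has likelihood ratio $\Psi(\|A'y\|)$, where Ψ is strictly increasing and does not depend on $n$. With $\varphi^*=\mathbf 1\{\|A'y\|>c_\alpha\}$,
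$$E_n\big[|\varphi^*-\varphi_n|\,|\Psi-\Psi(c_\alpha)|\big]=\big(\Pi_\alpha(1)-E_n[\varphi_n\Psi]\big)-\Psi(c_\alpha)\big(\alpha-E_n\varphi_n\big)\le o(1),$$
by efficiency and validity. The factor $|\Psi-\Psi(c_\alpha)|$ is almost surely positive and has a fixed law. Hence $\varphi_n-\varphi^*\to0$ in probability under $N(z_n,I)$, and by contiguity under $N(\mu_n+e_n,I)$. As $A'e_n=0$,
$$E\varphi_n(\mu_n+e_n+\varepsilon)=\Pi_\alpha(\lambda_n)+o(1)\ge\Pi_\alpha(tb)+o(1).$$
This again contradicts (10).

### Sufficiency

Assume (E) and $\kappa_\eta\to0$ for all η. Proposition 7 gives $\ell_A\to0$. Fix $0<\alpha_0<\alpha$ and $\delta>0$. We construct tests that are valid at level α for all large $n$ and have power at least
$$\Pi_{\alpha_0}(\|A'\mu\|/\sigma)-\delta-o(1) \tag{14}$$
at $N(\mu,\sigma^2I)$, uniformly in μ and σ. Letting $\alpha_0\uparrow\alpha$ and $\delta\downarrow0$ sufficiently slowly, and never rejecting for the initial values of $n$, then proves the theorem.

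**Constants.** Take $\alpha_0<\alpha_1<\alpha_2<\alpha$ and put $\zeta=(\alpha-\alpha_2)^2$. Make the following choices in order.

- Choose $\Theta>1$ and $\gamma>0$ so that $c=c_{\alpha_0}/\Theta$ satisfies $(c-3\gamma)\Theta^{-4}-\gamma>c_{\alpha_1}$.
- Choose $\rho>0$ with $12\sqrt\rho+\rho\le\zeta/2$, and then $\Gamma\ge1$ with $8k/\Gamma^2\le\rho\delta/4$.
- For $L=\lceil\theta n\rceil$, let $a_n$ be the largest Frobenius norm of the block deleted in forming $A_{[s]}$, $|s|<L$. By (E), $\limsup_na_n\to0$ as $\theta\to0$. Fix $\theta\in(0,1/2)$ so that $C_*a_n\le\gamma$ and $4a_n^2/\gamma^2\le\rho\delta/4$ for large $n$.
- Put $\eta=\theta\zeta/16$, so that $2\eta(n+L)\le\zeta L/4$. For large $n$ we have $C_*\kappa_\eta\le\gamma$.

**The test.** Let $F_s(y)=\mathbf 1\{\|A_{[-s]}'(My)_{[s]}\|>c_{\alpha_1}\hat\sigma(y)\}$. Reject when all of the following hold:

- (T1) $\|A'y\|>c\hat\sigma(y)$.
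- (T2) $y$ is regular.
- (T3) $\|A_{[s]}'(My)_{[s]}\|\le\gamma\hat\sigma(y)$ for all but at most $\rho L$ shifts with $|s|<L$.
- (T4) $\sum_sw_sF_s(y)\le\alpha_2$.

The test is invariant under scaling and under adding elements of $\mathcal Z$.

**Validity.** Apply Lemma 6 to an arbitrary $u$, and put $r_j=Mu^{(j)}$, so that $(u-x)^{(j)}=r_j+e_j$. Let $i,j\in J'$ be rejected windows and let $s=j-i$. By (5),
$$A_{[-s]}'(r_i)_{[s]}=A_{[-s]}'(e_j)_{[-s]}+A_{[-s]}'(r_j)_{[-s]}-A_{[-s]}'(e_i)_{[s]}. \tag{15}$$
We bound the three terms on the right.

- Since $A'e_j=A'u^{(j)}-A'x^{(j)}$, (T1) shows that the first has norm at least $(c-C_*\kappa_\eta-C_*a_n)\sigma_j\ge(c-2\gamma)\sigma_j$.
- By (T3), the second has norm at most $\gamma\sigma_j$, except for at most $\rho L^2$ pairs $(i,j)$.
- The third is $(\tau^sA)'e_i$. By (7) it has norm at most $\gamma\sigma_i$, except for at most $Ln\ell_AC_*^2/\gamma^2=o(L^2)$ pairs.

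For the remaining pairs, (15) has norm at least $\big((c-3\gamma)\Theta^{-4}-\gamma\big)\sigma_i$, so $F_s(u^{(i)})=1$. Now include the pairs with a member in $J\setminus J'$. The number of ordered pairs of rejected windows with $F_{j-i}(u^{(i)})=0$ is at most
$$2L\big(6\sqrt\rho L+\eta(n+L)\big)+\rho L^2+o(L^2)\le\zeta L^2$$
for large $n$, uniformly in $u$. With $I_j$ the indicator that window $j$ is rejected, this says
$$\sum_{i,j}I_iI_j\le\zeta L^2+\sum_{i,j}I_iF_{j-i}(u^{(i)}).$$
Take expectations under a stationary law and put $\pi=EI_0$. By (6) and (T4),
$$\pi^2\le\zeta+E\Big[I_0\sum_sw_sF_s(U^{(0)})\Big]\le\zeta+\alpha_2\pi .$$
Hence $\pi\le\alpha_2+\sqrt\zeta=\alpha$.

**Power.** Take $\sigma=1$. Conditions (T2)–(T4) depend only on $M\varepsilon$. Each $\hat\sigma_s$ has at least $n/2-2k$ degrees of freedom. Exponential $\chi^2$ tail bounds therefore give $\max_s|\hat\sigma_s-1|\to0$ in probability.

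We have $E\|P_s(M\varepsilon)_{[s]}\|^2\le2k$. Since $A'M=0$, we also have $E\|A_{[s]}'(M\varepsilon)_{[s]}\|^2\le a_n^2$. These two norms exceed $\Gamma/2$ and $\gamma/2$, respectively, with probability at most $\rho\delta/4$. By Markov's inequality, (T2) and (T3) each fail with probability at most $\delta/2+o(1)$.

For (T4), the Gaussian vectors $N_s=(\tau^sA)'M\varepsilon$ have covariance at most $I_q$. By (7),
$$\sum_{s,s'}w_sw_{s'}\|\operatorname{Cov}(N_s,N_{s'})\|_F^2\le qn\ell_A/L\to0 .$$
Choose $0<c''<c'<c_{\alpha_1}$ with $P(\chi_q>c'')<\alpha_2$. Let $g$ be continuous with $\mathbf 1\{\|v\|>c'\}\le g(v)\le\mathbf 1\{\|v\|>c''\}$. Then $Eg(N_s)\le P(\chi_q>c'')$.

The covariance of $g(N_s)$ and $g(N_{s'})$ is a continuous function of the joint covariance matrix, which ranges over a compact set. It vanishes when the cross-covariance does. So the variance of $\sum_sw_sg(N_s)$ tends to zero, and (T4) holds with probability tending to one.

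Finally, (T1) holds whenever $\|A'Y\|>c_{\alpha_0}$ and $\hat\sigma\le\Theta$. This proves (14). ∎

### Proof of Corollary 5

If $\ell_A\to0$, then (S) holds with $\mathcal D=\mathcal Z$ and $\mathcal W=\operatorname{span}A$. Theorem 2 and scale invariance give statement 2, which implies statement 3.

Assume statement 3. Multiply the sinusoid in the proof of Proposition 7 by an independent $\chi_2$ variable. The resulting process $V$ is stationary Gaussian, and
$$P\big(\|MV\|\le1,\ \|A'V\|\ge\sqrt{\ell_A/8}\big)\ge\tfrac12\big(e^{-1/8}-e^{-1/2}\big)>\tfrac18 .$$
The necessity argument uses size control only for the errors ε and $tV+\varepsilon$. Both are Gaussian with positive definite Toeplitz covariance. With $\alpha=1/10$ and $\eta=1/8$, that argument yields $\ell_A\to0$. ∎

## 8. Examples and a comparison

The examples show that the modulus can vanish, stay bounded without vanishing, or be infinite.

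**Example 1: stationary regressors.** Let $\mathcal D$ be spanned by $(t/n)^j\cos\omega_lt$ and $(t/n)^j\sin\omega_lt$, $0\le j\le d_l$, for finitely many fixed frequencies including zero. Let $x_t$ be a stationary ergodic vector process, independent of $U$, with finite nonsingular covariance. Center it, and assume that the spectral measures of its coordinates have no atoms. Distributed lags and long-memory regressors are allowed. Let the design consist of $\mathcal D$ and $x_t$, and let the hypothesis concern the coefficients of $x_t$. Then (L) and (S) hold almost surely, with $\mathcal W$ spanned by the centered regressors.

To see this we use the standard proof of the uniform Wiener–Wintner theorem. For each coordinate and $H\le n$, van der Corput's inequality gives
$$\sup_\omega\Big|\frac1n\sum_tx_te^{i\omega t}\Big|^2\le\frac2H\sum_{|h|<H}\Big|\frac1n\sum_tx_tx_{t+h}\Big| .$$
Let $n\to\infty$ using the ergodic theorem, and then $H\to\infty$ using Wiener's lemma. The left side tends to zero almost surely, so $\ell(\mathcal W)\to0$.

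By summation by parts, the cross-products of $x_t$ with the deterministic regressors are $o(n)$. After omitting the sines that vanish identically, $X'X/n$ thus has a nonsingular limit. Hence $h_{tt}\le C(1+\|x_t\|^2)/n$, and the ergodic theorem gives (L).

**Example 2: a random regressor with arbitrary controls.** Let $\mathcal Z$ be any deterministic space of dimension $k-1$, and let the tested regressor $x$ be i.i.d. $N(0,1)$. The projection of $x$ on a deterministic space of bounded dimension is $O_P(1)$. Hence $\|A-x/\sqrt n\|\to0$ and $\ell_A\to0$ in probability.

Also $x_{[s]}'x_{[-s]}=O_P(\sqrt n)$ for $s\ne0$. By (12), $D_s\to0$ in probability for every sequence of shifts with $0<|s|=o(n)$. Applying (13) with $L/n\to0$ slowly shows that $\kappa_\eta\to0$ in probability. The controls may include breaks or realized random walks.

**Example 3: a level shift.** Let $n$ be even, and test the second coefficient in the regression on $(1,\mathbf 1\{t>n/2\})$. Then $A_t=\pm n^{-1/2}$. The frequency $2\pi/n$ gives $\ell_A\ge4/\pi^2$.

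For $0<|s|\le n/4$, (12) gives
$$(1+D_s)^{-1}=\frac{4|s|}n\Big(1-\frac{2|s|}n\Big)\ge\frac{2|s|}n .$$
With $L=\lceil n/4\rceil$ and $\ell_A\le1$, inequality (13) becomes $\eta\le80/b^2+4/n$. Thus $\kappa_\eta^2\le160/\eta$ for $n\ge8/\eta$. A valid test can therefore detect shifts of order $\sigma/\sqrt n$. However, $\kappa_{1/2}^2\ge2/\pi^2$, so no valid sequence is efficient at a level below $1/2$.

**Example 4: means and trends.** Suppose $\mathcal M$ contains all polynomials of degree at most $d$, but $\mathcal Z$ omits one of them, say $v$. Every window $v^{(j)}$ lies in $\mathcal M$, and $A'v^{(j)}\ne0$ for all but at most $d$ values of $j$. Periodically repeating a long stretch of a large multiple of $v$ shows that $\kappa_\eta=\infty$ for all $\eta<1$. By Theorem 3(a), every valid test has infimal power at most α beyond any distance from the null. This parallels the negative results of Pötscher and Preinerstorfer (2019) for trend tests.

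Finally, we compare Theorem 2 with size control by an enlarged critical value. Let $k=q=1$, and let the regressor $x$ be i.i.d. $N(0,1)$, independent of the errors. The usual kernel HAC statistic is
$$T=(x'Y)^2/(\hat v'\mathsf W\hat v),\qquad\hat v_t=x_t(MY)_t .$$
Assume that $\mathsf W=(\mathsf w_{t-t'})$ is deterministic and positive semidefinite, with $\mathsf w_0=1$ and $\sum_h|\mathsf w_h|=o(n)$. Bartlett weights with any bandwidth $o(n)$ qualify.

**Proposition 8.** *Suppose that, given $x$, the test $\{T>C_n(x)\}$ has size at most $\alpha<1$ over Gaussian errors with positive definite Toeplitz covariance. Then $C_n\to\infty$ in probability. Under i.i.d. $N(0,1)$ errors, its power against $\beta=b/\sqrt n$ tends to zero for every $b$.*

*Proof.* Let the errors $u_t$ be either bounded and deterministic or i.i.d. $N(0,1)$. The variables $v_t=x_tu_t$ are independent and centered, with bounded fourth moments. Hence $\operatorname{Var}(v'\mathsf Wv)=O(n\sum_h\mathsf w_h^2)=o(n^2)$. Also $\|\hat v-v\|=O_P(1)$ and $\|\mathsf W\|=o(n)$. It follows that
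$$\hat v'\mathsf W\hat v=E\|u\|^2+o_P(n). \tag{16}$$

Take $u_t=\cos(\omega t+\phi)$ with $\omega\in(0,\pi)$ fixed. Then (16) holds uniformly in ϕ, because $\hat v'\mathsf W\hat v$ and $\|u\|^2$ are quadratic forms in $(\cos\phi,\sin\phi)$. So, with probability tending to one, the denominator of $T$ lies in $(0,n]$ for all ϕ. Under $H_0$ we then have
$$T\ge|z(\omega)|^2\cos^2\big(\phi+\arg z(\omega)\big),\qquad z(\omega)=n^{-1/2}\sum_tx_te^{i\omega t}.$$

A sinusoid with uniform phase and independent $\chi_2$ amplitude is a weak limit of the admissible Gaussian errors, as one sees by adding vanishing white noise. The set $\{T>C_n,\ \hat v'\mathsf W\hat v>0\}$ is open and scale invariant, so it has probability at most α under uniform ϕ. Therefore $C_n\ge|z(\omega)|^2\cos^2(\pi\alpha/2)$ with probability tending to one.

This holds simultaneously for any finite set of frequencies. The corresponding $|z(\omega)|^2$ converge to independent exponential variables, so $C_n\to\infty$ in probability. Under $\beta=b/\sqrt n$ and i.i.d. normal errors, (16) gives $T=O_P(1)$. ∎

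For this same design, the test of Theorem 2 controls size over all stationary processes and attains the oracle's local power.
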